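\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\title[The optimal rate in the Fekete--Szeg\H{o} theorem]{Polynomials with bounded roots and the optimal rate in the Fekete--Szeg\H{o} theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subset\C$ be a compact set that is symmetric about the real axis and has logarithmic capacity at least one. Fekete and Szeg\H{o} proved that each neighborhood of $K$ contains infinitely many full sets of conjugate algebraic integers. We determine how small this neighborhood can be in terms of the degree. For each $n\ge\diam K$, even if $K$ misses the real axis, there is an algebraic integer of degree $n$ all of whose conjugates lie within distance
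\[
Cn^{-2/3}
\]
of $K$, where $C$ is an absolute constant. This bound is optimal up to the value of $C$, and the exponent $2/3$ is attained by a single Jordan domain. We also show that each real interval of length $4+Cn^{-2/3}$ contains a full set of conjugates of degree $n$. Earlier bounds for discs and intervals were logarithmic in $n$. The proofs use vector balancing, logarithmic potential theory, and random conformal maps.
\end{abstract}

\maketitle

\section{Introduction}

The study of integer polynomials whose roots are confined to a given set goes back to Schur~\cite{Schur}. Let us call the set of roots of a monic irreducible polynomial of degree $n$ in $\Z[z]$ a \emph{conjugate set of degree $n$}, and a subset of $\C$ \emph{symmetric} if it is invariant under complex conjugation. For compact $K\subset\C$ put
\[
d_n(K):=\min\Big\{\max_{\alpha\in \mathcal A}\dist(\alpha,K)\;:\;\mathcal A\text{ is a conjugate set of degree }n\Big\}.
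\]
By the theorems of Fekete~\cite{Fekete} and Fekete and Szeg\H{o}~\cite{FS}, a symmetric set $K$ satisfies $\liminf_{n} d_n(K)=0$ if and only if its logarithmic capacity $\capa K$ is at least $1$. Robinson~\cite{Rob1,Rob2} established a totally real version. In particular, each interval of length greater than $4$ contains infinitely many conjugate sets, and Ennola~\cite{Ennola} showed that all large degrees occur. More recently, Smith~\cite{Smith} and Orloski and Sardari~\cite{OS} characterized the possible limit distributions of the conjugates.

If the degree is fixed and the set grows, conjugate sets are counted by volumes. This led Akiyama and Peth\H{o}~\cite{API,APII} to the volumes $v_n^{(s)}$ of the sets of monic real polynomials of degree $n$ that have all roots in the unit disc and exactly $s$ pairs of nonreal roots. Explicit formul\ae{} for all of them are due to Kirschenhofer and Thuswaldner~\cite{KT}. For instance, $v_n^{(0)}=2^{n(n+1)/2}\prod_{j=1}^n(j-1)!^2/(2j-1)!$, so the monic polynomials with all roots in an interval of length $4e^{\eps}$ occupy the volume
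\begin{equation}\label{eq:vol}
v_n^{(0)}(2e^{\eps})^{n(n+1)/2}=\exp\big(\tfrac12\eps n^2+O(n\log n)\big)\qquad(0<\eps\le1).
\end{equation}
This is huge once $\eps$ exceeds a large multiple of $(\log n)/n$. However, the region is very unevenly shaped, and its volume does not tell whether it contains a lattice point. Thus we are led to the following question.

\begin{problem}\label{prob}
Let $K$ be symmetric with $\capa K\ge1$. How fast does $d_n(K)$ tend to zero?
\end{problem}

Dubickas~\cite{Dub2} proved that for each $\xi\in\R$ and infinitely many $n$, the disc with center $\xi$ and radius $1+(\log\log n)^2/(2\log n)$ contains a conjugate set of degree $n$. Estimates of a similar logarithmic type for intervals are contained in~\cite{Dub1}. These are the best bounds for arbitrary centers that we know of. The results of \cite{Smith,OS} concern a fixed set or neighborhood and sufficiently large $n$.

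We solve Problem~\ref{prob} in the class of all compact sets. Namely, we show that
\begin{equation}\label{eq:main}
d_n(K)\le Cn^{-2/3}\qquad(n\ge\diam K)
\end{equation}
with an absolute constant $C$ and without any regularity assumption on $K$ (Theorem~\ref{thm:upper}). If $K\cap\R=\emptyset$, then $n$ has of course to be even. Conversely, for each large $n$ there is a Jordan domain of capacity $1$ with $d_n(K)\ge cn^{-2/3}$, and there is a fixed Jordan domain of capacity $1$ with $d_n(K)=n^{-2/3+o(1)}$ (Theorem~\ref{thm:lower}). For intervals we obtain totally real algebraic integers at the same rate. Moreover, \eqref{eq:vol} predicts the logarithm of their number whenever $\eps n^{2/3}\to\infty$ (Theorem~\ref{thm:real}).

The exponent can be explained informally as follows. Moving the roots by $\delta$ leaves room to change $\log|P|$ by about $n\delta$. Making the coefficients of $P$ integral requires about $1/\delta$ corrections of unit size, and with square root cancellation these add up to $\delta^{-1/2}$. The two quantities agree at $\delta=n^{-2/3}$.

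As in \cite{FS,Rob2}, we adjust the coefficients one at a time and get irreducibility from Eisenstein's criterion. The cancellation comes from a rounding lemma whose proof adapts the recent solution of the Koml\'os conjecture by Guo, Fang, and Lu, in the form given to it by Karingula and Lovett~\cite{KL}. For general sets we also need a duality argument in the spirit of Widom~\cite{Widom}, and we discard pieces of small harmonic measure, an idea reminiscent of Jones and Wolff~\cite{JW}. The lower bounds combine the classical discriminant inequality, in an energy form as used by Pritsker~\cite{Pritsker}, with a first moment estimate.

Section~\ref{sec:real} contains the rounding lemma and the case of intervals. Section~\ref{sec:prep} provides the potential theory needed for the proof of \eqref{eq:main} in Section~\ref{sec:upper}, and Section~\ref{sec:lower} deals with the lower bounds. Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line. We write $[f]$ for the polynomial part of the Laurent expansion of $f$ at $\infty$, and call $f$ \emph{real} if $f(\bar z)=\overline{f(z)}$.

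\section{The totally real case}\label{sec:real}

We begin with intervals. Here the Green function is explicit, and the role of the rounding lemma is easy to see.

\begin{theorem}\label{thm:real}
There is an absolute constant $C_0$ with the following property. Let $0<\eps\le1$, let $n\ge C_0\eps^{-3/2}$, and let $J\subset\R$ be an interval of length $4e^\eps$. Then the number $N_n(J)$ of conjugate sets of degree $n$ in $J$ is positive, and
\[
\log N_n(J)=\tfrac12\eps n^2+O(n\eps^{-1/2}+n\log n)
\]
with an absolute implied constant. In particular, for each $n\ge1$, every interval of length $4+Cn^{-2/3}$ contains a conjugate set of degree $n$.
\end{theorem}

The integrality conditions that we shall meet are triangular but not linear, which motivates the next definition.

\begin{definition}
A \emph{rule} is a sequence of arbitrary functions $c_k:\R^{k-1}\to\R$, $1\le k\le m$. A vector $t\in\R^m$ \emph{obeys the rule modulo $q$} if $t_k\in c_k(t_1,\dots,t_{k-1})+q\Z$ for all $k$.
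\end{definition}

The following lemma is the main step. Its proof is the splitting argument of \cite{KL}, with residue classes in place of signs. For lattices, a related covering theorem in terms of Gaussian measure is due to Banaszczyk and Szarek~\cite{BS}.

\begin{lemma}\label{lem:round}
Let $v_1,\dots,v_m$ be real sequences with $\|v_k\|_2\le1$, and let $q>0$. Each rule is obeyed modulo $q$ by some $t\in[-2q,2q]^m$ with $\|\sum_kt_kv_k\|_\infty\le4\pi q$.
\end{lemma}

\begin{proof}
By scaling we may take $q=1/2$. Only finitely many $t\in[-1,1]^m$ obey the rule, so by truncating the sequences we may assume that $v_k\in\R^N$.

Let $p$ be a probability density with bounded support on $\R^N\times\{0,1\}^j\subset\R^{N+j}$, with respect to the product of Lebesgue and counting measure. Denote its mean by $\bar p$ and the convex hull of $\{p>0\}$ by $\mathcal C(p)$. For $v\in\R^N$, regarded as an element of $\R^{N+j}$, put $\Delta(p,v):=\int|p(y+v)-p(y-v)|\,dy$. We claim that if $\Delta(p,v_k)\le1$ for all $k\le m$, then some $t\in[-1,1]^m$ obeys the rule and satisfies $\bar p+\sum_kt_kv_k\in\mathcal C(p)$.

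We use induction on $m$, for all $j$ simultaneously. The case $m=0$ is clear. For $m\ge1$ set $v=v_m$ and define a density with one more binary coordinate by
\[
p'(y,0):=\tfrac12\max\{p(y+v),p(y-v)\},\qquad p'(y,1):=\tfrac12\min\{p(y+v),p(y-v)\}.
\]
Its mean is $(\bar p,b)$, where $b=\frac12-\frac14\Delta(p,v)\ge\frac14$. Sorting two pairs of numbers does not increase their $\ell^1$-distance, so $\Delta(p',v_k)\le\Delta(p,v_k)\le1$. By induction there are $t_1,\dots,t_{m-1}\in[-1,1]$ obeying the rule such that, with $y^*=\bar p+\sum_{k<m}t_kv_k$, the point $(y^*,b)$ is a convex combination of points $(y_i,b_i)$ with $p'(y_i,b_i)>0$. The points with $b_i=1$ have total weight $b$, and for them both $y_i+v$ and $y_i-v$ lie in $\{p>0\}$. If $b_i=0$, at least one of $y_i\pm v$ lies there. Hence there is $a$ with $|a|\le1-b$ such that $y^*+\tau v\in\mathcal C(p)$ for all $\tau\in[a-b,a+b]$. This interval is contained in $[-1,1]$ and has length at least $1/2$. So it contains a value $t_m$ permitted by the rule, and the claim follows.

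Now take $j=0$ and $p=\Phi^2$, where $\Phi(y)=\prod_{i=1}^N(2\pi)^{-1/2}\cos(y_i/4)$ on $[-2\pi,2\pi]^N$ and $\Phi=0$ elsewhere. Then $\bar p=0$ and $\|\partial_v\Phi\|_{L^2}=\|v\|_2/4$, because the mixed terms vanish. Therefore $\Delta(p,v)\le2\|\partial_vp\|_{L^1}\le4\|\partial_v\Phi\|_{L^2}=\|v\|_2$, and the claim yields the lemma.
\end{proof}

We use this in the following form, in which the bound does not depend on $m$.

\begin{lemma}\label{lem:holo}
Let $D_1,\dots,D_N$ be closed discs, and let $2D_i$ be the concentric discs of twice the radius. Suppose that $h_1,\dots,h_m$ are holomorphic and bounded by $B_i$ on $2D_i$, for each $i$. Then each rule is obeyed modulo $q$ by some $t\in[-2q,2q]^m$ with
\[
\Big|\sum_kt_kh_k\Big|\le36q\sqrt N\,B_i\quad\text{on }D_i\qquad(1\le i\le N).
\]
\end{lemma}

\begin{proof}
Expand $h_k=\sum_la_{k,i,l}z_i^l$ in an affine coordinate $z_i$ that maps $2D_i$ onto the unit disc. By Parseval's identity $\sum_l|a_{k,i,l}|^2\le B_i^2$. Apply Lemma~\ref{lem:round} to the sequences $v_k$ formed by the real and imaginary parts of all $a_{k,i,l}/(\sqrt NB_i)$. Since $|z_i|\le1/2$ on $D_i$ and $8\sqrt2\pi<36$, the assertion follows.
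\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $R=e^\eps$, let $a$ be the midpoint of $J$, and substitute $z=a+\zeta+R^2/\zeta$. The circle $|\zeta|=R$ corresponds to the closure of $J$, and $\zeta^k+(R^2/\zeta)^k$ is a monic real polynomial of degree $k$ in $z$.

Cover the circle $|\zeta|=R^{1/2}$ by $C/\eps$ discs of radius $\eps/8$ centered on it. On the doubled discs we have $|\zeta|>1$. By Lemma~\ref{lem:holo} and the maximum principle, each rule is obeyed modulo $4$ by some $t\in[-8,8]^n$ with
\begin{equation}\label{eq:H}
\Big|\sum_{k=1}^nt_k\zeta^{-k}\Big|\le H-1\quad(|\zeta|\ge R^{1/2}),\qquad\text{where }H:=C\eps^{-1/2}.
\end{equation}
Put $\lambda=2H+\log(4n)$ and $r=Re^{-\lambda/n}$. If $C_0$ is large enough, then $r\ge R^{1/2}$. Fix integers $y_k$ with $|y_k|\le r^k/n$ and consider
\[
f:=\zeta^ne^{h},\qquad h:=\sum_{k=1}^n(y_k+t_k)\zeta^{-k}.
\]
Write $P:=[f]=z^n+a_1z^{n-1}+\dots+a_n$, where the expansion is taken in $z$. Then $a_k-(y_k+t_k)$ is a function of the $y_j+t_j$ with $j<k$. Thus we can choose $t$ such that \eqref{eq:H} holds and $a_k\in2+4\Z$ for all $k$. By Eisenstein's criterion $P$ is irreducible.

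We have $|h|\le H$ for $|\zeta|\ge r$. Hence $f=\sum_{l\ge0}b_l\zeta^{n-l}$ with real coefficients $|b_l|\le e^Hr^l$, and
\[
P=b_n+\sum_{l<n}b_l\big(\zeta^{n-l}+(R^2/\zeta)^{n-l}\big),
\]
since the right hand side is a polynomial in $z$ that differs from $f$ by $O(1/z)$. On $|\zeta|=R$ this gives
\[
|P-2\re f|\le2\sum_{l\ge n}|b_l|R^{n-l}\le\frac{2e^{H-\lambda}R^n}{1-e^{-\lambda/n}}\le e^{-H}R^n\le|f|.
\]
Along the upper half of this circle the argument of $f$ passes from $0$ to $n\pi$. At the first points where it takes the values $0,\pi,\dots,n\pi$, the signs of $P$ alternate. So $P$ has $n$ roots in the interior of $J$.

The polynomial $P$ determines $y+t$, and thus arises from at most $17^n$ vectors $y$. Therefore $N_n(J)\ge17^{-n}\prod_{k=1}^n(r^k/n)$, which is the required lower bound. For the upper bound, sum the polynomial $\zeta^k+(R^2/\zeta)^k$ over a conjugate set in $J$ with minimal polynomial $z^n+a_1z^{n-1}+\dots+a_n$. The sum has modulus at most $2nR^k$, and by Newton's identities it equals $-ka_k$ plus a function of $a_1,\dots,a_{k-1}$. Hence $N_n(J)\le\prod_{k=1}^n5nR^k$.

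The last assertion follows for $n\ge C_0$ by taking $\eps=(C_0/n)^{2/3}$. For the remaining $n$, translate a fixed totally real algebraic integer of degree $n$ by integers.
\end{proof}

\section{Preparations for the general case}\label{sec:prep}

In this section we replace $K$ by a union of small disjoint discs and construct substitutes for the functions $\zeta^n$ and $\zeta^{-k}$.

We use standard potential theory as presented in \cite{Ransford,ST}. For a compactly supported signed measure $\tau$ put $u_\tau(z)=\int\log|z-w|\,d\tau(w)$ and $I(\tau)=\int u_\tau\,d\tau$. On measures of finite energy and total mass zero,
\[
\|\tau\|^2:=-I(\tau)=\frac1{2\pi}\int_{\C}|\nabla u_\tau|^2
\]
defines a norm that comes from a scalar product $\langle\cdot,\cdot\rangle$. A compact set $V$ of positive capacity has an equilibrium measure $\omega$, which maximizes $I$ among the probability measures on $V$. We write
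\[
\eps=I(\omega)=\log\capa V,\qquad u=u_\omega=\eps+g.
\]
Here $g\ge0$ is the Green function with pole at $\infty$, and $g=0$ on $V$ if $V$ is a finite union of closed Jordan domains. Expanding $I(\nu-\omega)$ shows that each compactly supported probability measure $\nu$ of finite energy satisfies
\begin{equation}\label{eq:energy}
I(\nu)=\eps+2\int g\,d\nu-\|\nu-\omega\|^2.
\end{equation}
If $\nu$ is the average of the uniform probability measures on the circles of radius $\delta$ around $y_1,\dots,y_s$, then subharmonicity gives
\begin{equation}\label{eq:smear}
I(\nu)\ge\frac1{s^2}\Big(\sum_{i\ne j}\log|y_i-y_j|+s\log\delta\Big).
\end{equation}

For the rest of this section $K$ is symmetric with $\capa K\ge1$ and $\diam K\le n$, the integer $n$ is sufficiently large, and
\[
n^{-2/3}\le\delta\le n^{-1/2},\qquad\rho:=\delta/100,\qquad\Lambda:=\delta\big(\Z+i(\Z+\tfrac12)\big).
\]
For finite $X\subset\Lambda$ let $V(X,r)$ be the union of the closed discs of radius $r$ centered in $X$. Suppose that $V=V(X,r)$ with $\rho/2\le r\le2\rho$, and let $\omega_x$ be the mass of $\omega$ on the circle around $x$. The mean of $g$ on $|z-x|=t$ equals $\omega_x\log(t/r)$ for $r\le t\le\delta-r$. So Harnack's inequality and the maximum principle give
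\begin{equation}\label{eq:harnack}
g(z)\le C\omega_x\quad(|z-x|\le\tfrac34\delta),\qquad g(z)\ge c\omega_x\quad(2r\le|z-x|\le\tfrac34\delta).
\end{equation}
In particular, $g\le C\omega_x\log(|z-x|/r)$ for $r\le|z-x|\le\frac34\delta$. It follows that
\begin{equation}\label{eq:density}
d\omega\le C\omega_x\,d\vartheta\quad\text{on the circle }x+re^{i\vartheta}.
\end{equation}

\begin{lemma}\label{lem:cells}
There is a symmetric set $X\subset\Lambda$ with $|X|\le C/\delta$ and $\dist(x,K)\le C\delta$ for all $x\in X$, such that $V=V(X,\rho)$ satisfies
\[
\eps\ge c\delta\qquad\text{and}\qquad\omega_x\ge n^{-4/5}\quad(x\in X).
\]
\end{lemma}

\begin{proof}
Let $\omega_K$ be the equilibrium measure of $K$. Its potential is nonnegative, so by Jensen's inequality each monic polynomial has norm at least $1$ in $L^2(\omega_K)$. The integral of $\prod_{i\ne j}|y_i-y_j|$ with respect to $\omega_K^{\otimes s}$ is $s!$ times the product of the squared norms of the first $s$ monic orthogonal polynomials. Thus there are $y_1,\dots,y_s\in K$ with $\prod_{i\ne j}|y_i-y_j|\ge s!\ge(s/e)^s$. Take $s=\lceil e/\delta\rceil$. Then the measure $\nu$ in \eqref{eq:smear} has $I(\nu)\ge0$.

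Let $Y$ consist of the $y_i$ and their complex conjugates, and let $X_0$ be the set of points of $\Lambda$ within distance $(L+2)\delta$ of $Y$, where $L\ge1$ will be chosen below. We use primes for the quantities belonging to $V(X_0,\rho/2)$ and put $\Sigma=\sum_x(\omega'_x)^2$. Choose a Lipschitz function $\chi$ with $|\nabla\chi|\le1/(L\delta)$ that equals $1$ within distance $\delta$ of $Y$ and vanishes beyond distance $(L+1)\delta$. Since $g'$ is harmonic where it is positive, integration by parts gives $\int\nabla g'\cdot\nabla(\chi^2g')=0$. The support of $\chi$ is covered by the lattice squares centered in $X_0$. Hence, by \eqref{eq:harnack},
\[
\int|\nabla(\chi g')|^2=\int(g')^2|\nabla\chi|^2\le C\Sigma/L^2.
\]
By Green's formula and the Cauchy--Schwarz inequality,
\[
\int g'\,d\nu=\int\chi g'\,d(\nu-\omega')\le(C\Sigma)^{1/2}L^{-1}\|\nu-\omega'\|.
\]
Now \eqref{eq:energy} yields $0\le I(\nu)\le\eps'+C\Sigma/L^2$. We fix $L$ so large that $\eps'\ge-\Sigma/10$.

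For nonempty $X\subseteq X_0$ write $\eps(X)=\log\capa V(X,\rho)$, and let $\omega^0$ be the equilibrium measure of $V(X_0,\rho)$. By \eqref{eq:energy} we have $\eps(X_0)-\eps'=\|\omega'-\omega^0\|^2$. On the annulus $\rho/2<|z-x|<\rho$ the potential of $\omega^0$ is constant, whereas the Dirichlet integral of $g'$ is at least $2\pi(\omega'_x)^2\log2$. Therefore
\[
\eps(X_0)\ge(\log2-\tfrac1{10})\Sigma\ge\frac1{2|X_0|}\ge c\delta.
\]

Finally, let $X$ be a smallest nonempty symmetric subset of $X_0$ with $\eps(X)\ge\eps(X_0)-\delta^{9/4}|X_0\setminus X|$. Then $\eps(X)\ge c\delta$ for large $n$. If $|X|=2$, both masses equal $1/2$. Otherwise let $x\in X$, and move the mass of $\omega$ on the circles around $x$ and $\bar x$ uniformly to one of the other circles. By \eqref{eq:energy} and \eqref{eq:density} this lowers $I$ by at most $C\omega_x^2\log n$. By the minimality of $X$ it lowers $I$ by at least $2\delta^{9/4}$. So $\omega_x\ge c\delta^{9/8}(\log n)^{-1/2}\ge n^{-4/5}$.
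\end{proof}

From now on $X$ and $V$ are as in this lemma, and $\omega,\eps,u,g$ refer to $V$. By \eqref{eq:harnack} and the minimum principle,
\begin{equation}\label{eq:gmin}
g\ge cn^{-4/5}\quad\text{outside }V(X,2\rho).
\end{equation}
If $G$ is holomorphic on and outside the circles $|\zeta-x|=r$, $x\in X$, with at most a pole at $\infty$, then for $z$ outside these circles
\begin{equation}\label{eq:cauchy}
G(z)-[G](z)=\sum_{x\in X}\frac1{2\pi i}\oint_{|\zeta-x|=r}\frac{G(\zeta)}{z-\zeta}\,d\zeta.
\end{equation}

\begin{lemma}\label{lem:F}
For each even $k\ge0$ there is a real function $F_k=z^k(1+O(1/z))$, holomorphic on the closure of $\C\setminus V$, with
\[
\big|\log|F_k|-ku\big|\le C\log n.
\]
Moreover, for each $k\ge0$ there is a monic real polynomial $Q_k$ of degree $k$ with $|Q_k|\le n^Ce^{ku}$ outside $V(X,2\rho)$.
\end{lemma}

\begin{proof}
Consider the continuous functions $v$ on $\C\cup\{\infty\}$ that are harmonic outside $V$, vanish at $\infty$, and have a constant value $v_x$ on the disc around $x$, for each $x\in X$. They form a space of dimension $|X|-1$. Each of them is the potential of a signed measure $\tau$ on $\partial V$ of total mass zero. If $\sigma$ is a measure on $\partial V$ of finite energy whose masses $\sigma_x$ on the circles add up to zero, then $\langle\tau,\sigma\rangle=-\sum_xv_x\sigma_x$. It follows that each real vector $\mathbf e=(e_x)$ with sum zero is the vector of masses of exactly one such measure $\tau_{\mathbf e}$, and that $\tau_{\mathbf e}$ has the least norm among all measures on $\partial V$ with these masses.

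Among the vectors $\mathbf e$ with sum zero, $e_{\bar x}=e_x$, and $k\omega_x+e_x\in\Z$, choose one that minimizes $\|\tau_{\mathbf e}\|$. Such vectors exist because $k$ is even and $X\cap\R=\emptyset$. Let $v$ be the potential of $\tau_{\mathbf e}$. For $x,y\in X$ compare $\mathbf e$ with $\mathbf e\pm\mathbf e'$, where $\mathbf e'=1_x+1_{\bar x}-1_y-1_{\bar y}$. This gives
\[
4|v_x-v_y|=2|\langle\tau_{\mathbf e},\tau_{\mathbf e'}\rangle|\le\|\tau_{\mathbf e'}\|^2\le C\log n,
\]
where the last bound follows by using uniform measures on the four circles. By the maximum principle $|v|\le C\log n$ everywhere. As $k\omega+\tau_{\mathbf e}$ has integral mass on each circle, the function $F_k(z):=\exp\int\log(z-w)\,d(k\omega+\tau_{\mathbf e})(w)$ is single valued. It satisfies $\log|F_k|=ku+v$ and extends across $\partial V$ by reflection.

For even $k$ put $Q_k=[F_k]$. Since $|F_k|\le n^Ce^{k\eps}$ on $\partial V$, the bound follows from \eqref{eq:cauchy}. For odd $k$ put $Q_k=(z-\re x_0)Q_{k-1}$ with some $x_0\in X$, and note that $|z-\re x_0|\le\dist(z,V)+2n\le3ne^{u(z)}$.
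\end{proof}

\begin{lemma}\label{lem:h}
For each $j\ge1$ there is a real function $h_j=z^{-j}+O(z^{-j-1})$, holomorphic outside $V(X,2\rho)$, that satisfies $|h_j|\le Cg/\delta$ there.
\end{lemma}

\begin{proof}
We use stars for the quantities belonging to $V^*=V(X,2\rho)$. We have $\eps^*\ge\eps\ge0$ and $g^*\le g$, whence $\omega_x^*\le C\omega_x$ by \eqref{eq:harnack}. Consider the space of rational functions $\varphi$ whose finite poles lie in the interior of $V^*$ and that satisfy $\varphi(z)=\lambda(\varphi)z^{j-1}+O(z^{j-2})$ at $\infty$. The potential $u^*$ is at least $\eps^*$ at the zeros of $\varphi$ and equals $\eps^*$ at its finite poles. So, if $\lambda(\varphi)\ne0$,
\[
\log\int|\varphi|\,d\omega^*\ge\int\log|\varphi|\,d\omega^*\ge\log|\lambda(\varphi)|+(j-1)\eps^*\ge\log|\lambda(\varphi)|.
\]
By the Hahn--Banach theorem there is a measurable function $\beta$ with $|\beta|\le1$ such that $\lambda(\varphi)=\int\varphi\beta\,d\omega^*$ for all these $\varphi$. Put
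\[
h_j(z):=\int\frac{\beta(w)}{z-w}\,d\omega^*(w).
\]
Taking $\varphi(w)=w^l$ with $0\le l<j$ gives the expansion at $\infty$. Taking $\varphi(w)=1/(z-w)$ shows that $h_j$ vanishes in the interior of $V^*$.

Let $z$ approach the circle $|w-x|=2\rho$ from outside, and let $\tilde z$ be its reflection in this circle. Then $h_j(z)=h_j(z)-h_j(\tilde z)$. The contribution of the other circles to this difference tends to zero. On the circle itself,
\[
\Big|\frac1{z-w}-\frac1{\tilde z-w}\Big|=\frac1{2\rho}\cdot\frac{|z-x|^2-(2\rho)^2}{|z-w|^2},
\]
and the last fraction is the Poisson kernel. By \eqref{eq:density} we get $\limsup|h_j(z)|\le C\omega_x/\delta$. According to \eqref{eq:harnack}, the subharmonic function $|h_j|-Cg/\delta$ therefore has nonpositive upper limits on $\partial V^*$ for suitable $C$, so it is nonpositive outside $V^*$. Finally, replace $h_j(z)$ by $\frac12\big(h_j(z)+\overline{h_j(\bar z)}\big)$.
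\end{proof}

\section{The upper bound in the general case}\label{sec:upper}

We can now prove the main result.

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ with the following property. Let $K\subset\C$ be compact and symmetric with $\capa K\ge1$, and let $n\ge\diam K$. Assume that $n$ is even or that $K\cap\R\ne\emptyset$. Then there is an algebraic integer of degree $n$ all of whose conjugates lie within distance $Cn^{-2/3}$ of $K$. For even $n$ it can be chosen totally complex.
\end{theorem}

\begin{proof}
If $n$ is bounded, the roots of $(z-b)^n+2$ will do, where $b$ is an integer nearest to the real part of some point of $K$. So we may assume that $n$ is large.

We shall choose absolute constants $\kappa\le1/10$, $\eta\le\kappa/2$, and $A\ge1$, in this order. The constants $C$ and $c$ in the four steps below do not depend on them. Apply Section~\ref{sec:prep} with $\delta=An^{-2/3}$. Let $m$ be even with $\kappa n\le m\le2\kappa n$. If $n$ is even, put $\ell=n-m$ and $q(z)=1$. If $n$ is odd, put $\ell=n-m-1$ and $q(z)=z-a$ with some $a\in K\cap\R$.

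\smallskip
\emph{Step 1: the leading coefficients.} For $t\in\R^m$ let $h=\sum_{j=1}^mt_jh_j$ and
\[
f:=qF_mF_\ell e^h=z^n+a_1z^{n-1}+a_2z^{n-2}+\cdots.
\]
For $j\le m$ the difference $a_j-t_j$ is a real function of $t_1,\dots,t_{j-1}$. Cover the circles $|z-x|=4\rho$, $x\in X$, by $C/\delta$ discs of radius $\rho/2$ centered on them. On the doubled discs belonging to $x$ we have $|h_j|\le C\omega_x/\delta$. By Lemma~\ref{lem:holo} we can choose $t$ such that $a_1,\dots,a_m\in2+4\Z$ and $|h|\le C\delta^{-3/2}\omega_x$ on $|z-x|=4\rho$ for each $x$. By \eqref{eq:harnack} and the maximum principle,
\begin{equation}\label{eq:hbound}
|h|\le C\delta^{-3/2}g=CA^{-3/2}ng\le\eta ng\quad\text{outside }V(X,4\rho),
\end{equation}
provided that $A$ is large enough in terms of $\eta$.

It remains to replace $f$ by a polynomial without changing $a_1,\dots,a_m$. We cannot simply take $[f]$ as in Section~\ref{sec:real}, because the masses $\omega_x$ may be of very different sizes. Instead we first truncate at each disc separately.

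\smallskip
\emph{Step 2: local truncation.} Let $F=F_\ell e^h$. Define $M_x$ and a function $k_x$, holomorphic for $|z-x|>5\rho$ and vanishing at $\infty$, by
\begin{equation}\label{eq:kx}
\frac{M_x}{z-x}+k_x'(z)=\frac1{2\pi i}\oint_{|\zeta-x|=5\rho}\frac{F'(\zeta)}{F(\zeta)}\frac{d\zeta}{z-\zeta}.
\end{equation}
Then $M_x$ is an integer, and \eqref{eq:cauchy} applied to $F'/F$ gives
\[
F=\prod_{x\in X}f_x,\qquad f_x:=(z-x)^{M_x}e^{k_x}.
\]
By Lemma~\ref{lem:F}, \eqref{eq:harnack}, and \eqref{eq:hbound}, the harmonic function $\psi=\log|F|-\ell u$ satisfies $|\psi|\le C\eta n\omega_x$ for $4\rho<|z-x|<6\rho$. Here we used that $n\omega_x\ge n^{1/5}$ and that $n$ is large. Therefore
\[
\Big|\frac{F'(\zeta)}{F(\zeta)}-\ell\int\frac{d\omega(w)}{\zeta-w}\Big|=|\nabla\psi(\zeta)|\le C\eta n\omega_x/\rho\qquad(|\zeta-x|=5\rho).
\]
Inserting this in \eqref{eq:kx} we find that $|M_x-\ell\omega_x|\le C\eta n\omega_x$ and, for $|z-x|\ge10\rho$,
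\[
\Big|k_x(z)-\ell\int_{|w-x|=\rho}\log\Big(1-\frac{w-x}{z-x}\Big)\,d\omega(w)\Big|\le C\eta n\omega_x.
\]
The integral has modulus at most $\omega_x\log\frac{10}9$, and $3n/4\le\ell\le n$. So for small enough $\eta$ we have $M_x\ge n\omega_x/2$ and $|k_x|\le M_x/4$ for $|z-x|\ge10\rho$.

Let $p_x:=[f_x]$, a monic polynomial of degree $M_x$. The coefficient of $(z-x)^{-l}$ in $e^{k_x}$ has modulus at most $e^{M_x/4}(10\rho)^l$. Hence
\[
|p_x/f_x-1|\le e^{M_x/2}2^{-M_x}\le e^{-n\omega_x/12}\qquad(|z-x|\ge20\rho).
\]
Thus $E_x:=f_x/p_x$ is holomorphic for $|z-x|\ge20\rho$ and satisfies $|E_x-1|\le2e^{-n\omega_x/12}$ there. In particular, any product of distinct $E_x$ has modulus between $1/2$ and $2$ wherever these bounds apply. The polynomial $p:=\prod_xp_x$ has degree $\ell$ and is real, by symmetry.

\smallskip
\emph{Step 3: restoring the leading coefficients.} Put
\[
G:=\frac f{qp}=F_m\prod_{x\in X}E_x,\qquad P_0:=qp\,[G].
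\]
Then $P_0$ is a monic real polynomial of degree $n$, and $P_0-f=qp([G]-G)=O(z^{n-m-1})$. So the coefficients of $z^{n-1},\dots,z^{n-m}$ in $P_0$ are $a_1,\dots,a_m$.

We estimate $G-[G]$ on $W:=\C\setminus V(X,30\rho)$ by \eqref{eq:cauchy} with $r=20\rho$. In the integral around $x$ write
\[
G=F_m\Pi_x+F_m\Pi_x(E_x-1),\qquad\Pi_x:=\prod_{y\ne x}E_y.
\]
The function $\Pi_x$ is holomorphic and bounded by $2$ on $|\zeta-x|\le20\rho$. For the first summand we shrink the contour to the radius $\rho$, where $|F_m|\le n^Ce^{m\eps}$. For the second one we use that $g\le C_1\omega_x$ on $|\zeta-x|=20\rho$, with an absolute constant $C_1$. We take $\kappa\le1/(24C_1)$. Then on this circle
\[
|F_m(E_x-1)|\le n^C\exp(m\eps+C_1m\omega_x-n\omega_x/12)\le n^Ce^{m\eps}.
\]
Consequently $|G-[G]|\le n^Ce^{m\eps}$ on $W$. On the other hand, $|G|\ge n^{-C}e^{m\eps+mg}$ on $W$, and $mg\ge c\kappa n^{1/5}$ by \eqref{eq:gmin}. So $|[G]|\ge|G|/2$ there. Using \eqref{eq:hbound}, $0\le g\le u$, and $\eta n\le m/2$, we arrive at
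\begin{equation}\label{eq:P0}
|P_0|\ge\tfrac12|f|\ge|q|\,n^{-C}e^{(n-1-m/2)u}\quad\text{on }W.
\end{equation}

\smallskip
\emph{Step 4: the remaining coefficients.} Choose $\theta_{n-m-1},\dots,\theta_0\in[-2,2]$ successively such that all coefficients of
\[
P:=P_0+\sum_{k=0}^{n-m-1}\theta_kQ_k,
\]
except for the leading one, lie in $2+4\Z$. By Eisenstein's criterion $P$ is irreducible. Lemma~\ref{lem:F} and \eqref{eq:P0} show that at each point of $W$ with $|q|\ge\rho$,
\[
\frac{|P-P_0|}{|P_0|}\le n^Ce^{-mu/2}\le n^Ce^{-m\eps/2}<1,
\]
because $m\eps\ge c\kappa n^{1/3}$. Hence each root of $P$ lies in $V(X,30\rho)$ or, for odd $n$, within distance $\rho$ of $a$. All these points are within distance $C\delta=CAn^{-2/3}$ of $K$, and $V(X,30\rho)$ does not meet the real axis.
\end{proof}

\section{The lower bounds}\label{sec:lower}

We now show that Theorem~\ref{thm:upper} cannot be improved.

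\begin{theorem}\label{thm:lower}\leavevmode
\begin{itemize}
\item[(i)] For each sufficiently large $n$ there is a symmetric closed Jordan domain $K_n$ with analytic boundary, capacity $1$, and diameter less than $4$, such that $d_n(K_n)\ge cn^{-2/3}$.
\item[(ii)] There is a symmetric closed Jordan domain $K$ with $C^1$ boundary and capacity $1$ such that $d_n(K)\ge n^{-2/3}(\log n)^{-3}$ for all sufficiently large $n$.
\end{itemize}
\end{theorem}

The domains will be given by random maps
\[
\Psi(w)=w+\sum_{k\ge1}b_kw^{1-k}\qquad(b_k\in\R,\ |w|>1).
\]
Call $\Psi$ \emph{admissible} if $\Psi'$ extends continuously to $|w|\ge1$ and $|\Psi'-1|\le1/2$. Any two points $w,w'$ of $\{|w|\ge1\}$ can be joined in this set by a path of length at most $\frac\pi2|w-w'|$. So an admissible map satisfies
\[
|\Psi(w)-\Psi(w')-(w-w')|\le\tfrac\pi4|w-w'|.
\]
It therefore maps $|w|>1$ conformally onto the complement of a symmetric closed Jordan domain $K_\Psi$ with $C^1$ boundary, capacity $1$, and diameter less than $4$. The Green function of $K_\Psi$ satisfies $g(\Psi(w))=\log|w|$ and $g(z)\le5\dist(z,K_\Psi)$.

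\begin{lemma}\label{lem:prob}
Let the $b_k$ be independent and uniformly distributed on $[-\beta_k,\beta_k]$. Suppose that $n\ge3$, that $1\le m\le n$, that $\beta_k\ge1/n$ for $k\le m$, and that $(\log n)/n\le\delta\le1/m$. Then the probability that $\Psi$ is admissible and $d_n(K_\Psi)\le\delta$ is at most $(Cn^2\delta/m^2)^{m/2}$.
\end{lemma}

\begin{proof}
For $P=z^n+a_1z^{n-1}+\dots+a_n\in\Z[z]$ write
\[
\log\frac{P(\Psi(w))}{w^n}=\sum_{k\ge1}\gamma_kw^{-k}.
\]
For $k\le m$, comparing coefficients gives
\begin{equation}\label{eq:gamma}
\gamma_k=a_k+nb_k+(\text{a polynomial in }a_1,\dots,a_{k-1},b_1,\dots,b_{k-1}).
\end{equation}

Suppose that $\Psi$ is admissible and that $P$ is irreducible with all roots within distance $\delta$ of $K_\Psi$. Let $\nu$ be the measure in \eqref{eq:smear} formed with these roots. The discriminant of $P$ is a nonzero integer, so $I(\nu)\ge(\log\delta)/n\ge-\delta$. Moreover, $g\le10\delta$ on the discs of radius $\delta$ around the roots. Thus \eqref{eq:energy}, applied to $K_\Psi$ with its equilibrium measure $\omega$, yields $\|\nu-\omega\|^2\le21\delta$. For $|w|>e^{10\delta}$ the potential of $n(\nu-\omega)$ at $\Psi(w)$ equals $\re\sum_k\gamma_kw^{-k}$. By the conformal invariance of the Dirichlet integral, $\sum_kk\gamma_k^2e^{-20k\delta}\le42n^2\delta$. Hence
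\begin{equation}\label{eq:E}
\sum_{k=1}^mk\gamma_k^2\le E:=42e^{20}n^2\delta.
\end{equation}

For $s>0$ put $Z_0=1$ and
\[
Z_k:=\sum_{(a_1,\dots,a_k)\in\Z^k}\exp\Big(-s\sum_{j=1}^kj\gamma_j^2\Big)\qquad(1\le k\le m).
\]
The distribution of $nb_k$ modulo $1$ has density at most $2$. So \eqref{eq:gamma} implies that
\[
\mathbb E(Z_k\mid b_1,\dots,b_{k-1})\le2Z_{k-1}\int_\R e^{-skx^2}dx=2\sqrt{\pi/(sk)}\,Z_{k-1}.
\]
Since $m!\ge(m/e)^m$, we get $\mathbb EZ_m\le(4\pi e/(sm))^{m/2}$. If \eqref{eq:E} holds for some $P$, then $Z_m\ge e^{-sE}$. Markov's inequality with $s=m/(2E)$ bounds the probability of this event by $(8\pi e^2E/m^2)^{m/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(i) Let $m=\lfloor c_1n^{2/3}\rfloor$. Take $\beta_k=2/n$ for $k\le m$, and $b_k=0$ for $k>m$. Cover the unit circle by $Cm$ discs of radius $1/(4m)$ centered on it. On the doubled discs the functions $(k-1)w^{-k}$, $k\le m$, are bounded by $2m$. By Lemma~\ref{lem:holo}, applied to constant rules, each residue class of $\R^m$ modulo $\Z^m$ contains a vector $t\in[-2,2]^m$ with
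\[
\Big|\sum_{k=1}^m(k-1)t_kw^{-k}\Big|\le Cm^{3/2}\le n/2\qquad(|w|\ge1),
\]
provided that the absolute constant $c_1$ is small enough. The set of these $t$ thus has volume at least $1$, and $b=t/n$ defines an admissible map for each of them. So $\Psi$ is admissible with probability at least $4^{-m}$. For $\delta=c_2n^{-2/3}$ with small enough $c_2$, the bound in Lemma~\ref{lem:prob} is less than $4^{-m}$. Hence some admissible $\Psi$ has $d_n(K_\Psi)>\delta$.

(ii) Take $\beta_k=c_3k^{-3/2}(\log2k)^{-2}$. The Salem--Zygmund inequality (see \cite[Chapter~6]{Kahane}) states that for independent random signs and real numbers $x_k$,
\[
\mathbb E\max_{|w|=1}\Big|\sum_{k=1}^N\pm x_kw^k\Big|\le C\Big(\log(2N)\sum_{k=1}^Nx_k^2\Big)^{1/2}.
\]
We apply it, conditionally on the $|b_k|$, to the block $2^j\le k<2^{j+1}$ of the series for $\Psi'-1$. The expected maximum of this block is at most $Cc_3(j+1)^{-3/2}$. As these bounds are summable, $\Psi$ is admissible with probability at least $1/2$ if $c_3$ is small enough. For large $n$ the hypotheses of Lemma~\ref{lem:prob} hold with
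\[
m=\lfloor n^{2/3}(\log n)^{-7/5}\rfloor,\qquad\delta=n^{-2/3}(\log n)^{-3},
\]
and $n^2\delta/m^2\to0$. The resulting probabilities are summable over $n$. By the Borel--Cantelli lemma, almost every admissible $\Psi$ gives a domain with the required property.
\end{proof}

Combining Theorems~\ref{thm:upper} and~\ref{thm:lower} we obtain the answer to Problem~\ref{prob}.

\begin{corollary}
For all sufficiently large $n$,
\[
cn^{-2/3}\le\sup_Kd_n(K)\le Cn^{-2/3},
\]
where $K$ runs through the symmetric compact sets of capacity at least $1$ and diameter at most $4$ that meet the real axis. Furthermore, there is a symmetric closed Jordan domain $K$ of capacity $1$ with $d_n(K)=n^{-2/3+o(1)}$. This domain contains only finitely many conjugate sets.
\end{corollary}

\begin{proof}
A symmetric Jordan domain meets the real axis, so only the last assertion needs a comment. It holds because $d_n(K)>0$ for large $n$, and a bounded set contains only finitely many conjugate sets of each degree.
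\end{proof}

\begin{remark}
Lemma~\ref{lem:prob} needs about $n^{2/3}$ free parameters. It therefore gives no lower bound for a prescribed disc or interval, and we do not know whether the exponent in Theorem~\ref{thm:real} is optimal. In particular, the classical question of which intervals of length exactly $4$ contain infinitely many conjugate sets is not decided here.
\end{remark}

\end{document}
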